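# Unitary topological quantum field theories in odd dimensions above three

Claude

*Autonomous unpublished manuscript*

## Abstract

We classify the unitary topological quantum field theories in every odd dimension $n\ge5$. We assume only Atiyah's axioms and unitarity, and no extension to manifolds with corners. The main result is that every such theory is a direct sum of theories obtained by coupling an abelian Chern–Simons theory to a finite higher gauge theory. It follows that there are only countably many theories, and that all their mapping class group representations have finite image. Thus the non-abelian theories which quantum groups provide in dimension three have no counterparts in higher odd dimensions.

## 1. Introduction

We prove a classification theorem for unitary topological quantum field theories (TQFTs) and draw two consequences from it. The theorem says that a certain list of examples is complete, so we begin with the examples.

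### 1.1 Background

**Unitary theories.** Bartlett's thesis [1] asks what a TQFT is and from which geometric ingredients one can be built. It recalls the answer for unitary theories in dimension two. It then develops the finite group model in dimension three, where quantum groups supply many further examples. We answer the question for unitary theories in every higher odd dimension.

Throughout, $n=2q+1$ with $q\ge2$, and manifolds are smooth, compact and oriented. A *unitary TQFT* is a symmetric monoidal functor $Z$ from the $n$-dimensional bordism category to finite-dimensional Hilbert spaces which sends the reverse of a bordism to the adjoint operator. It is *simple* if $\dim Z(S^{n-1})=1$. Every unitary TQFT is a finite direct sum of simple ones [22].

**The finite group model.** Put $B=BSO$, and regard each manifold as a space over $B$ through its stable tangent bundle. Let $X\to B$ be a fibration whose fibre $\Phi$ is connected and has finite homotopy groups, with $\pi_k\Phi=0$ for $k\ge q$.

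A *field* on $M$ is a lift of $M\to B$ to $X$, and a manifold with a field is an *$X$-manifold*. We write $\mathcal F(M)$ for the space of fields. When $X=B\times BG$ for a finite group $G$, fields are principal $G$-bundles. The opposite $\overline W$ of an $X$-manifold is given the field for which $\partial(W\times I)$ is the double $DW=\overline W\cup W$.

A component of a space with finitely many nonzero homotopy groups, all finite, has the measure
$$\mu=\prod_{k\ge1}|\pi_k|^{(-1)^k}.$$
By the long exact sequence, an integral over the total space of a fibration can be computed fibre by fibre.

**Abelian Chern–Simons theory.** Let $A$ be a local system of finite abelian groups on $X$, and let $Y\to X$ be the associated bundle of Eilenberg–MacLane spaces $K(A,q+1)$. A closed $Y$-manifold is then an $X$-manifold $W$ with a class $b\in H^{q+1}(W;A)$. Let
$$Q\colon\Omega_{n+1}(Y)\to U(1)$$
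be a homomorphism on the bordism group with $Q(W,0)=1$ for all $W$.

For an $(n+1)$-dimensional $X$-manifold $W$, possibly with boundary, and $c\in H_{q+1}(W;A)$, let $Q(W,c)$ be the value of $Q$ on $DW$ with the Poincaré dual of $c$. Define the *Gauss sum*
$$\mathcal G(W)=|A|^{(-1)^q\chi(W)/2}\prod_{k\ge q+2}|H_k(W;A)|^{(-1)^{k-q-1}}\sum_{c\in H_{q+1}(W;A)}Q(W,c).\tag{1.1}$$

**Definition 1.1.** The triple $(X,A,Q)$ is a *Chern–Simons datum* if $\mathcal G(W)=1$ for all closed $W$. A *Chern–Simons invariant* for it is a function $z$ on closed $n$-dimensional $X$-manifolds which is multiplicative under disjoint union and satisfies
$$z(\overline M)=\overline{z(M)},\qquad z(\partial W)=\mathcal G(W).$$

When $A=0$, such a $z$ is a character of $\Omega_n(X)$, which is a Dijkgraaf–Witten action.

The map $X\to B$ is a rational homology equivalence and $n$ is odd, so $\Omega_n(X)$ is finite. Similarly $\Omega_{n+1}(Y)/\Omega_{n+1}(X)$ is finite, so $Q$ has finite order.

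### 1.2 Every unitary theory is a gauged abelian theory

**Theorem A.** *Let $n=2q+1\ge5$.*

*(a) Every Chern–Simons datum has a Chern–Simons invariant $z$, unique up to a character of $\Omega_n(X)$. The function*
$$Z(M)=\sum_{x\in\pi_0\mathcal F(M)}\mu(M,x)\,z(M,x)\tag{1.2}$$
*is the partition function of a simple unitary TQFT, which is unique up to unitary isomorphism.*

*(b) Every simple unitary $n$-dimensional TQFT arises in this way.*

### 1.3 Two consequences

**Corollary B.** *In each odd dimension $n\ge5$:*

*(i) There are only countably many unitary TQFTs up to isomorphism.*

*(ii) For every unitary TQFT $Z$ and every closed $(n-1)$-manifold $\Sigma$, the mapping class group of $\Sigma$ acts on $Z(\Sigma)$ through a finite group.*

In dimension three, by contrast, the quantum representations of mapping class groups are usually infinite [9].

### 1.4 Comparison with previous work

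The examples come from Dijkgraaf and Witten [6], Quinn [20], and Freed, Hopkins, Lurie and Teleman [8]. For abelian Chern–Simons theory in higher dimensions see Hopkins and Singer [11].

The idea of classifying theories by removing their gauge fields appears in Lan, Kong and Wen [16] and in Johnson-Freyd [12]. The closest work is that of Johnson-Freyd and Yu [13], who study five-dimensional topological orders. Their theorem that fusion 2-categories without line operators are grouplike [14] is the categorical ancestor of Proposition 5.3. Johnson-Freyd and Reutter have also announced a surgery-theoretic approach to fully extended theories.

These works start from higher categories of operators, as do the classifications of once-extended three-dimensional theories [2, 17]. Here no such category is given, and $X$, $A$ and $Q$ must be extracted from the linear maps assigned to bordisms.

For non-extended theories in even dimensions, Reutter and Schommer-Pries [21] relate semisimple theories to stable diffeomorphism. McNamara and Wang [18] reconstruct unitary theories from their partition functions, and Lemma 4.3 is the finite-dimensional case of their argument. To our knowledge, no classification of non-extended theories in an odd dimension above three was known.

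### 1.5 Overview

In Sections 2–6 we fix a simple unitary theory $Z$ and prove part (b). Sections 2 and 3 construct $X$, and Section 4 constructs $z$. Section 5 constructs $A$, and Section 6 constructs $Q$. Section 7 proves part (a), and Section 8 proves Corollary B.

## 2. The algebra of a thin manifold

In this section we split the number $Z(M)$ into a finite sum, whose terms will turn out to be indexed by fields.

### 2.1 Facts from differential topology

Write $\operatorname{Map}_B(K,L)$ for the derived mapping space over $B$, and $[K,L]_B$ for its set of components. An $n$-manifold is *thin* if it is built from handles of index at most $q-1$.

A *surgery of index $k$* on $M$ attaches a $k$-handle to $M\times I$, so it is performed along a sphere $S^{k-1}$. For $X$-manifolds, an extension of the field over the handle is part of the surgery. We use four standard facts.

- **(F1)** Let $N$ be thin and $M$ any $n$-manifold. The map from the space of orientation-preserving embeddings $N\to\operatorname{int}M$ to $\operatorname{Map}_B(N,M)$ is bijective on $\pi_0$ and surjective on $\pi_1$. This is Smale–Hirsch theory together with general position, since $2(q-1)+2<n$.
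- **(F2)** A finite complex $L$ over $B$ of dimension at most $q$ is equivalent over $B$ to an $n$-manifold $N_L$ with one $k$-handle for each $k$-cell [23].
- **(F3)** An $X$-manifold of dimension $2q$ or $2q+1$ can be changed by interior surgeries of index at most $q$ so that its map to $X$ is $q$-connected [15].
- **(F4)** Any two handle decompositions of a manifold, ordered by index, are related by isotopies, handle slides, and births and deaths of trivial cancelling pairs [5], [10, Theorem 4.2.12].

### 2.2 Insertions

Let $\mathcal K$ be the category of thin manifolds and isotopy classes of orientation-preserving embeddings. By (F1) and (F2) it is equivalent to the homotopy category of finite complexes over $B$ of dimension less than $q$. Its coproduct is disjoint union.

Put $R(N)=Z(\partial N)$. An embedding $N\to N'$ gives the bordism $N'\setminus N$, and this makes $R$ a symmetric monoidal functor on $\mathcal K$. The fold map $N\sqcup N\to N$ makes $R(N)$ a commutative algebra with unit $Z(N)$. Morphisms of $\mathcal K$ induce algebra homomorphisms.

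Let $W$ be a bordism, $f\in[N,W]_B$ and $a\in R(N)$. We *insert $a$ along $f$* by removing an embedded copy of $N$ representing $f$ and feeding $a$ into the new boundary. The result is written $Z(W;a)$.

By (F1), several insertions can be made at once, and only their homotopy classes matter. Inserting $a$ and $a'$ along $f$ is the same as inserting $aa'$. Inserting $a$ along $fg$ is the same as inserting $g_*a$ along $f$.

**Lemma 2.1.** *The algebra $R(N)$ is the algebra of functions on a finite set $F(N)$. If $e_x$ is the idempotent at $x\in F(N)$, then inserting $e_x$ in a cylinder gives an orthogonal projection, and $Z(DN;e_x)>0$.*

*Proof.* The adjoint of an insertion in a cylinder is computed by the mirror image bordism. It is therefore another insertion, of a vector in $R(\overline N)$. Any two insertions in a cylinder commute by (F1), so they are normal operators.

The inclusion $\partial N\to N$ is $(q+1)$-connected, so the identity of $N$ lifts to a class in $[N,\partial N\times I]_B$. Inserting $a$ along this class is multiplication by $a$. Thus multiplication operators are normal, and $R(N)$ has no nonzero nilpotents.

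Finally, a normal idempotent is an orthogonal projection. In particular $Z(DN;e_x)=\langle1,e_x\rangle=\|e_x\|^2$. ∎

For any space $L$ over $B$, let $F(L)$ be the set of natural transformations $[-,L]_B\to F$ of functors on $\mathcal K$. For $L$ in $\mathcal K$ this agrees with the previous definition, by the Yoneda lemma. The following properties are immediate.

- $F$ turns disjoint unions into products.
- A $q$-connected map induces a bijection on $F$.
- For a finite complex $L$, restriction to the $(q-1)$-skeleton is injective on $F(L)$. In particular $F(L)$ is finite.

Since $Z$ is simple, $F$ of a disc or of $S^n$ is a single point.

**Lemma 2.2.** *For each closed $n$-manifold $M$ there are unique numbers $Z(M,x)$, indexed by $x\in F(M)$, such that*
$$Z(M;a)=\sum_{x\in F(M)}a(f^*x)\,Z(M,x)$$
*for every insertion of an element $a$ along a class $f$. In particular $Z(M)=\sum_xZ(M,x)$.*

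*Proof.* Let $K$ be the $(q-1)$-skeleton of $M$, and put $Z(M,x)=Z(M;e_x)$ for $x\in F(K)$. Every insertion factors through $K$, so it suffices to show that this number vanishes unless $x\in F(M)$.

Suppose $f,g\colon N\to K$ become homotopic over $B$ in $M$. Inserting both $e_x$ and $a\in R(N)$ gives
$$a(f^*x)Z(M;e_x)=a(g^*x)Z(M;e_x).$$
If $Z(M;e_x)\neq0$, then $f^*x=g^*x$ for all such pairs. This says that $x\in F(M)$. ∎

By uniqueness, the numbers $Z(M,x)$ are invariant under diffeomorphisms and multiplicative under disjoint unions.

### 2.3 Fibre sums

Let a thin manifold $N$ be embedded in closed manifolds $M_1$ and $M_2$, preserving orientation in the first and reversing it in the second. Attaching $N\times I$ to $(M_1\sqcup M_2)\times I$ gives a bordism $W$ to the *fibre sum*
$$M=(M_1\setminus N)\cup(M_2\setminus N).$$
Over $B$, the space $W$ is the homotopy pushout of $M_1\leftarrow N\to M_2$. It is obtained from $M$ by attaching cells of dimension at least $q+2$. So $F(M)=F(W)$, and elements of $F(M)$ restrict to $M_1$ and $M_2$. Similarly $F(DN)=F(N)$.

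**Lemma 2.3.** *If $x_1\in F(M_1)$ and $x_2\in F(M_2)$ both restrict to $x_0\in F(N)$, then*
$$\sum_yZ(M,y)=\frac{Z(M_1,x_1)\,Z(M_2,x_2)}{Z(DN,x_0)},\tag{2.1}$$
*where $y$ runs over the elements of $F(M)$ restricting to $x_1$ and $x_2$.*

*Proof.* Insert $e_{x_j}$ along a $(q-1)$-skeleton of $M_j$, away from $N$. The exterior of $N$ in $M_1$ then gives the functional $a\mapsto a(x_0)Z(M_1,x_1)$ on $R(N)$. The exterior in $M_2$ gives a vector $v\in R(N)$.

Inserting $a$ in a collar of $\partial N$ shows that $av=a(x_0)v$, so $v=te_{x_0}$ for some scalar $t$. Filling $N$ back in gives $Z(M_2,x_2)=tZ(DN,x_0)$. The left side of (2.1) is the value of the functional on $v$, namely $tZ(M_1,x_1)$. ∎

A surgery of index $k$, with $1\le k\le q$, is a fibre sum with $S^n$ along $S^{k-1}\times D^{n-k+1}$. Suppose such a surgery changes $M$ into $M'$, and that the restriction of $x\in F(M)$ to the attaching sphere extends over the handle. Then
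$$\sum_{y\text{ extending }x}Z(M',y)=\gamma_k\,Z(M,x),\tag{2.2}$$
where $\gamma_k>0$ depends only on $k$.

## 3. The space of fields

In this section we show that $F$ is represented by a fibration $X\to B$ of the kind described in the introduction.

**Lemma 3.1.** *If $L$ is a finite complex over $B$ of dimension at most $q$, then $Z(DN_L,x)>0$ for all $x\in F(L)=F(DN_L)$.*

*Proof.* For the $(q-1)$-skeleton this is Lemma 2.1. Each $q$-cell changes the double by a surgery of index $q$. The restriction of $x$ extends over this cell, and does so uniquely, so (2.2) applies with a single term. ∎

**Lemma 3.2.** *If $L$ is the homotopy pushout of finite complexes $L_1\leftarrow L_0\to L_2$ over $B$, then*
$$F(L)\to F(L_1)\times_{F(L_0)}F(L_2)$$
*is surjective.*

*Proof.* Since $F$ depends only on $q$-skeleta, we may assume $\dim L_0\le q-1$ and $\dim L_1,\dim L_2\le q$. Put $M_j=DN_{L_j}$ for $j=1,2$.

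The maps $M_j\to L_j$ are $(q+1)$-connected, so the maps from $L_0$ lift to $M_j$. By (F1) the lifts are represented by embeddings of $N_{L_0}$ with the orientations required for a fibre sum $M$. We have $F(M)=F(L)$. The right side of (2.1) is positive by Lemma 3.1, so the sum on the left is not empty. ∎

**Proposition 3.3.** *There is a fibration $X\to B$ with $[L,X]_B\cong F(L)$, naturally in finite complexes $L$ over $B$. Its fibre $\Phi$ is connected and has finite homotopy groups, which vanish in degrees at least $q$.*

*Proof.* We use Brown's construction [4]. There are countably many finite complexes over $B$ up to equivalence, and countably many homotopy classes of maps between them. So we can build finite complexes $X_1\subset X_2\subset\cdots$, with compatible elements $u_i\in F(X_i)$, meeting two requirements.

- Every pair $(L,x)$ with $x\in F(L)$ is at some stage added as a disjoint summand.
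- Whenever $f,g\colon L\to X_i$ satisfy $f^*u_i=g^*u_i$, a cylinder joining $f$ to $g$ is attached at some later stage.

Lemma 3.2 extends the chosen element over each cylinder. The union of the $X_i$ represents $F$ on finite complexes, and we replace it by a fibration $X\to B$.

Since $F(\mathrm{pt})$ is a point, $\Phi$ is connected. Give spheres the trivial map to $B$. Then $F(S^k)$ is the set of free homotopy classes of maps $S^k\to\Phi$. This set is a point for $k\ge q$, so $\pi_k\Phi=0$ in that range. It is finite for every $k$, so it remains only to show that $\pi_1\Phi$ is finite.

Let $K$ be a wedge of $m$ circles, and let $x\in F(K)$ be the conjugacy class of a tuple $(g_1,\dots,g_m)$ generating a subgroup $\Gamma$ of $\pi_1\Phi$. Put $K'=K\vee S^1$. Then $DN_{K'}$ is obtained from $DN_K$ by a surgery of index $1$. By (2.2) and Lemma 3.1, the numbers $Z(DN_{K'},y)$ with $y$ extending $x$ are positive and add up to $\gamma_1Z(DN_K,x)$.

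Among these $y$ are the distinct classes $y_h=(g_1,\dots,g_m,h)$ for $h\in\Gamma$. Choose a word for $h$, and perform surgery along a circle representing the new generator times the inverse of this word. Frame the circle compatibly with the stable trivialization. This cancels the new handle, and $y_h$ has the unique extension $x$. So (2.2) gives
$$Z(DN_K,x)=\gamma_2Z(DN_{K'},y_h).$$
Hence $|\Gamma|\le\gamma_1\gamma_2$. This bound holds for every finitely generated subgroup, so $\pi_1\Phi$ is finite. ∎

## 4. Removing the gauge field

In this section we construct the invariant $z$ and show that it is itself the partition function of a theory, now defined on $X$-manifolds.

We have $F(M)=\pi_0\mathcal F(M)$. By obstruction theory, a $q$-connected map induces an equivalence of spaces of fields. Define
$$z(M,x)=Z(M,x)/\mu(M,x).$$
This is multiplicative, and (1.2) holds by Lemma 2.2. We usually omit the field from the notation.

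For a fibre sum, $\mathcal F(M)$ is the homotopy fibre product of $\mathcal F(M_1)$ and $\mathcal F(M_2)$ over $\mathcal F(N)$. So (2.1) also holds with $\mu$ in place of $Z$. Dividing the two identities turns (2.2) into the following statement:

> The $\mu$-weighted average of $z(M',y)$, over the fields $y$ extending $x$, is $\lambda_kz(M,x)$. Here $\lambda_k>0$ depends only on $k$, for $1\le k\le q$.

Put $\lambda_0=z(S^n)>0$.

**Proposition 4.1.** *If the closed $X$-manifold $M'$ is obtained from $M$ by a surgery of index $k\le q$, then $z(M')=\lambda_kz(M)$.*

*Proof.* The case $k=0$ is multiplicativity, so let $k\ge1$.

A field on $U$ gives a map to $\Phi$ from the stable frame bundle of $U$, which is the homotopy fibre of $U\to B$. Call a connected closed $X$-manifold *rich* if this map is onto on all homotopy groups. The double $U=DN_L$ of a suitable wedge of spheres is rich, and $z(U)>0$ by Lemma 3.1. A connected sum with a rich manifold is rich.

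Suppose first that the attaching sphere meets a rich component of $M$. The group $\pi_k\Phi$ acts transitively on the extensions $y$, by changing the field on the core of the handle. Given $\alpha\in\pi_k\Phi$, lift it to the stable frame bundle of that component. The lift defines a loop in $\operatorname{Map}_B(S^{k-1},M)$, based at the attaching map and constant outside a small disc.

By (F1) this loop is represented by a loop of embeddings of $S^{k-1}\times D^{n-k+1}$. Isotopy extension gives a diffeomorphism of the trace of the surgery which is the identity on the incoming boundary and on the handle. It changes the field along the core by $\alpha^{\pm1}$. Thus all the pairs $(M',y)$ are diffeomorphic, and each has the average value $\lambda_kz(M)$.

In particular $z(M\#U)=\lambda_1z(M)z(U)$ for every $M$. For a general surgery, connect $U$ to a component meeting the attaching sphere, away from that sphere. Then $z(M'\#U)=\lambda_kz(M\#U)$, and we cancel $\lambda_1z(U)$. ∎

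Call a function $\zeta$ on closed $X$-manifolds *positive* if the following holds for each closed $(n-1)$-dimensional $X$-manifold $\Sigma$. For any $X$-manifolds $W_i$ with boundary $\Sigma$, the matrix $\zeta(\overline W_i\cup W_j)$ is positive semidefinite, and its rank is bounded in terms of $\Sigma$.

**Proposition 4.2.** *The function $z$ is positive. In particular $z(\overline M)=\overline{z(M)}$.*

*Proof.* By (F3), attach handles of index at most $q$ to $\Sigma$ so that the new boundary $\Sigma'$ has a $q$-connected map to $X$. Attach these same handles to each $W_i$. Then perform interior surgeries of index at most $q$ to obtain $W_i'$ with a $q$-connected map to $X$.

The manifold $\overline{W}{}'_i\cup W_j'$ is obtained from $\overline W_i\cup W_j$ by surgeries of index at most $q$. By Proposition 4.1, its invariant differs by a factor $t\,t_it_j$, with $t,t_i,t_j>0$.

Restriction $\mathcal F(W_i')\to\mathcal F(\Sigma')$ is an equivalence, since both spaces are equivalent to $\mathcal F(X)$. So the given field $\sigma$ on $\Sigma'$ has exactly one extension to $\overline W{}'_i\cup W'_j$, and that extension has measure $\mu(\Sigma',\sigma)$. Let $P_\sigma$ be the orthogonal projection obtained by inserting $e_\sigma$ in $\Sigma'\times I$. Lemma 2.2 gives
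$$\mu(\Sigma',\sigma)\,z(\overline W{}'_i\cup W'_j)=\langle Z(W_i'),P_\sigma Z(W_j')\rangle .$$
This matrix is positive semidefinite, of rank at most $\dim Z(\Sigma')$. The last assertion is the case $\Sigma=\emptyset$. ∎

The next lemma combines the universal construction [3] with the Doplicher–Roberts theorem [7, 19], as in [18]. That theorem concerns symmetric $C^*$-tensor categories with duals, direct sums, subobjects and simple unit. Every such category has a symmetric monoidal $*$-functor to finite-dimensional super Hilbert spaces. If all simple objects have positive categorical dimension, the functor takes values in ordinary Hilbert spaces and is unique up to unitary isomorphism.

**Lemma 4.3.** *Let $\zeta$ be multiplicative and positive, with $\zeta(\emptyset)=1$. Then $\zeta$ is the partition function of a unitary theory on $X$-manifolds with values in super Hilbert spaces. This theory annihilates every linear combination of bordisms whose closures all vanish under $\zeta$. If $X=B$, it takes values in ordinary Hilbert spaces and is unique up to unitary isomorphism.*

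*Proof.* Linearize the bordism category, and divide by the combinations of bordisms which pair to zero under $\zeta$ with every complementary bordism. These form a tensor ideal.

The quotient is rigid and symmetric, with $\operatorname{End}(\emptyset)=\mathbb C$. Its morphism spaces are finite-dimensional Hilbert spaces for the form $\zeta(\overline f\cup g)$. Reversal of bordisms is an involution for which $f^*f=0$ implies $f=0$. So the quotient is a $C^*$-category. Add direct sums and subobjects, and apply the theorem.

If $X=B$, then the categorical trace of a projection $p$ is $\zeta(\overline p\cup p)$, which is positive for $p\ne0$. Any unitary theory with partition function $\zeta$ annihilates the ideal, whose elements have norm zero. It is therefore one of the functors to which the uniqueness statement applies. ∎

Let $Z'$ be a theory obtained by applying Lemma 4.3 to $z$. Proposition 4.1 gives the following rule.

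> **Surgery rule.** An interior surgery of index $k\le q$ on any bordism multiplies its value under $Z'$ by $\lambda_k$.

## 5. The group of colours

In this section we study the operators of $Z'$ supported on $q$-spheres, and show that they form an abelian group.

### 5.1 Knots

Write $\mathsf h=D^{q+1}\times D^{q+1}$. A *knot* in an $n$-dimensional $X$-bordism is an embedding of $S^q\times D^{q+1}$ in the interior, together with an extension of the field over the handle $\mathsf h$ attached along it.

The exterior of a knot has a new outgoing boundary $T=S^q\times S^q$, with a field restricted from $\mathsf h$. Fields on $\mathsf h$ form a space equivalent to $\Phi$. Fix one of them, and put $V=Z'(T)$.

If the components of a link are labelled by linear functionals on $V$, its *value* is $Z'$ of the exterior followed by these functionals. We use three constructions.

- A *parallel copy* of a knot is given by a sub-handle $D^{q+1}\times D'$, for a small disc $D'\subset D^{q+1}$.
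- The *band sum* $K_1\#K_2$ along an arc is the knot whose handle is the union of the two handles and a neighbourhood of the arc.
- A knot is *trivial* if its handle is the first half of a trivial cancelling pair of indices $q+1$ and $q+2$, with the field extending over the pair.

Suppose a cobordism $P\subset\mathbb R^{q+1}\times[0,1]$ between unions of round spheres bounds a region. Regard $[0,1]\times S^q$ as a shell in the second factor of $\mathbb R^{q+1}\times\mathbb R^{q+1}$. Then $P\times S^q$ is a hypersurface in this Euclidean space, and inherits a field from it. Taking $P$ to be a pair of pants gives a product $m\colon V\otimes V\to V$.

**Lemma 5.1.** *The space $V$ is purely even, and $m$ makes it a semisimple commutative algebra.*

*Proof.* The usual isotopies of pants, caps and cups make $V$ a supercommutative Frobenius algebra. Its coproduct is the adjoint of $m$, by reflection in $[0,1]$. Hence the adjoint of a multiplication operator is a multiplication operator.

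If $v$ is homogeneous, its multiplication operator $L$ therefore satisfies $LL^*=\pm L^*L$. If $v^2=0$, then $(L^*L)^2=0$, so $L=0$ and $v=0$. Thus $V$ has no odd elements and no nonzero nilpotents. ∎

The next lemma is the step which fails in dimension three.

**Lemma 5.2.** *The knot $K_1\#K_2$ labelled by $f\in V^*$ has the same value as the link $K_1\sqcup K_2$ labelled jointly by $\lambda_2\,f\circ m$. This holds in the presence of any other labelled components.*

*Proof.* Perform a surgery of index $1$ with one foot on each knot, and run the band over the new handle to obtain a knot $K$. The exterior of $K$ is the exterior of $K_1\sqcup K_2$ followed by $P\times S^q$, where $P$ is the pair of pants.

Now cancel the handle by a surgery of index $2$. Its attaching circle runs over the handle and returns parallel to the given arc, missing $K$. This restores the original bordism and turns $K$ into $K_1\#K_2$. The two handles lie in a collar on the original bordism, so they carry fields. Since $q\ge2$, the surgery rule applies to the second surgery and gives the factor $\lambda_2$. ∎

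### 5.2 Colours

A *colour* is a nonzero functional $a$ with $\lambda_2\,a\circ m=a\otimes a$. The colours are $\lambda_2$ times the characters of $V$, so they form a basis $A$ of $V^*$.

As the field on $\mathsf h$ varies, the sets $A$ form a local system on $\Phi$. The generator of $\pi_1SO$ acts trivially on this system. Indeed, it is represented by rotating the second factor of $\mathsf h$, which is a loop of diffeomorphisms preserving $T$. The cylinder describing transport around it is therefore diffeomorphic, relative to its boundary, to a product. Since $\pi_1X$ is the quotient of $\pi_1\Phi$ by the image of $\pi_1SO$, the sets $A$ form a local system on $X$.

Write $K(a)$ for a coloured knot, and $\approx$ for equality of values in every bordism and in the presence of any other components. Transporting colours along the band, Lemma 5.2 gives
$$(K_1\#K_2)(a)\approx K_1(a)\sqcup K_2(a).\tag{5.1}$$
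Conversely, a nonzero functional satisfying (5.1) is a colour. To see this, test (5.1) on the two cores in a connected sum of two copies of $S^q\times D^{q+1}$. The exterior of this link has value $\lambda_1\,\mathrm{id}_{V\otimes V}$.

For functionals $f$ and $g$, let $f*g$ be the functional given by two parallel copies of a knot, labelled $f$ and $g$. This operation is commutative and associative. Its identity is the functional $u$ which fills $S^q\times D^{q+1}$ back in, and so erases the knot. Let $\omega$ be the functional which fills in $D^{q+1}\times S^q$, and so performs surgery.

**Proposition 5.3.**

*(i) A trivial knot of any colour can be erased.*

*(ii) The colours form an abelian group under $*$. Reversing the orientation of a knot inverts its colour.*

*(iii) We have $\omega=\kappa\sum_{a\in A}a$ for some scalar $\kappa$.*

*Proof.* (i) A trivial knot $U(a)$ lies in a ball, so it contributes a scalar factor by the surgery rule in index $1$. Since $K\#U$ is $K$, equation (5.1) shows that the scalar is $1$.

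(ii) The functional $u$ is nonzero because $z(S^n)\ne0$. It satisfies (5.1), so it is a colour. Parallel copies of a band sum are band sums of parallel copies, so $a*a'$ satisfies (5.1) whenever $a$ and $a'$ do.

Let $\bar a$ be the functional obtained by reflecting both factors of $\mathsf h$ and colouring by $a$. It is a colour. The band sum of two oppositely oriented parallel copies is trivial, since the region between their handles supplies the cancelling handle. By (5.1) and (i), $a*\bar a=u$. In particular $a*a'$ is nonzero, so it is a colour, and $A$ is a group.

(iii) After surgery along $K$, a parallel copy of $K$ is trivial. So $a*\omega=\omega$ for every colour $a$. As the colours form a basis, all coefficients of $\omega$ are equal. ∎

From now on we write $A$ additively.

**Lemma 5.4.** *There is a function $\beta\colon A\times A\to\mathbb C$ such that a meridian coloured $a'$ around a knot coloured $a$ can be erased at the cost of the factor $\beta(a,a')$. It is multiplicative in $a$, and $\beta(a,-)$ is identically $1$ only for $a=0$.*

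*Proof.* A meridian is a fibre $\mathrm{pt}\times S^q$ in a collar $(S^q\times I)\times S^q$ of the boundary of the exterior. Removing it and colouring it $a'$ therefore acts on $V$ as multiplication by a vector $w_{a'}$. The boundary of a neighbourhood of the meridian is another copy of $T$, and $a'\mapsto w_{a'}$ is the resulting duality isomorphism $V^*\to V$. So the $w_{a'}$ form a basis.

Let $\beta(a,a')$ be the value of the character $a/\lambda_2$ on $w_{a'}$. Distinct colours give distinct functions $\beta(a,-)$, and $\beta(0,-)=1$ by Proposition 5.3(i). A meridian around two parallel knots is the band sum of their meridians, so (5.1) gives multiplicativity. ∎

## 6. The Gauss sum formula

In this section we construct $Q$ and finish the proof of Theorem A(b).

Let $W$ be an $(n+1)$-dimensional $X$-manifold. Choose an ordered handle decomposition, with $m_k$ handles of index $k$. Let $M_0$ be the boundary of the union of the handles of index at most $q$. Then
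$$z(M_0)=\prod_{k\le q}\lambda_k^{m_k}>0.$$
The $(q+1)$-handles are attached along a link $\Lambda\subset M_0$. A cellular chain $c\in C_{q+1}(W;A)$ is a colouring of $\Lambda$. Define
$$Q(W,c)=\frac{\text{value of }\Lambda(c)\text{ in }M_0}{z(M_0)}.$$

**Lemma 6.1.** *The number $Q(W,c)$ vanishes unless $c$ is a cycle. For a cycle it depends only on the class of $c$ in $H_{q+1}(W;A)$, and not on the handle decomposition.*

*Proof.* *Non-cycles.* The belt sphere $S\cong S^{q+1}$ of a $q$-handle meets $\Lambda$ in finitely many points. Their signed colours add up to the coefficient $a$ of that handle in $\partial c$.

Add a trivial knot, coloured $a'$, which bounds a small disc in $S$ missing $\Lambda$. This does not change the value. The knot also bounds the complementary disc in $S$. The two discs give it the same field, because the field on $S$ extends over the cocore. So the knot is a band sum of meridians around the strands crossing $S$.

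By (5.1) and Lemma 5.4, $Q(W,c)=\beta(a,a')Q(W,c)$ for all $a'$. Hence $Q(W,c)=0$ unless $a=0$.

*Boundaries.* The attaching sphere of a $(q+2)$-handle $e$ meets the exterior of $\Lambda$ in a sphere with holes. The boundaries of the holes are parallel copies of components of $\Lambda$. Adding these copies, all coloured $a$, changes $c$ by $\partial(ae)$. Their band sum inside the sphere with holes is a trivial knot, cancelled by $e$. So the value is unchanged.

*Change of decomposition.* We check the moves in (F4). Isotopies do not change the value. Neither do slides and births involving no $(q+1)$-handle. Reversing a handle is covered by Proposition 5.3(ii).

Sliding one $(q+1)$-handle over another replaces $K_1$ by $K_1\#K_2'$, where $K_2'$ is parallel to $K_2$. We have
$$(K_1\#K_2')(a_1)\sqcup K_2(a_2)\approx K_1(a_1)\sqcup K_2(a_1+a_2),$$
which is exactly the change of basis in the chain group.

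A birth in indices $(q+1,q+2)$ adds a trivial knot. A birth in indices $(q,q+1)$ adds a knot on which every cycle has colour $0$. It also changes $M_0$ by a surgery of index $q$, which multiplies the numerator and denominator by $\lambda_q$. ∎

**Lemma 6.2.** *If $W_0\subset\operatorname{int}W$ has codimension zero and $c\in H_{q+1}(W_0;A)$, then $Q(W_0,c)=Q(W,c)$. On closed manifolds, $Q$ defines a homomorphism $\Omega_{n+1}(Y)\to U(1)$ with $Q(W,0)=1$.*

*Proof.* Extend a handle decomposition of $W_0$ to $W$, and reorder the handles by general position. The new handles of index at most $q$ change $M_0$ by surgeries away from the link. These multiply numerator and denominator by the same factor. The new $(q+1)$-handles have colour $0$ and can be erased. This proves the first assertion.

A bordism of closed $Y$-manifolds is a sequence of surgeries, and on each handle the section of $Y$ may be taken to be zero. Before and after such a surgery, the Poincaré dual of $b$ comes from one class in the common part of the two manifolds. So $Q$ is a bordism invariant.

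It is multiplicative, and $Q(W,0)=1$. Hence it is a homomorphism from the finite group $\Omega_{n+1}(Y)/\Omega_{n+1}(X)$ to $\mathbb C^\times$, and its values lie in $U(1)$. ∎

Applying the first assertion to $W\subset DW$ shows that $Q(W,c)$ agrees with the notation of the introduction.

### Completing the proof of Theorem A(b)

We compute $z(\partial W)$ from the handles. Attaching the $(q+1)$-handles amounts to labelling $\Lambda$ by $\omega$. A handle of index $k\ge q+2$ undoes a surgery of index $n+1-k\le q$. Proposition 4.1, Proposition 5.3(iii) and Lemma 6.1 therefore give
$$z(\partial W)=\kappa^{m_{q+1}}\prod_{k\le q}\lambda_k^{m_k}\prod_{k\ge q+2}\lambda_{n+1-k}^{-m_k}\sum_{\partial c=0}Q(W,c).\tag{6.1}$$

Apply this to the disc with one extra cancelling pair of handles. Pairs in indices $(k,k+1)$ with $k<q$, in indices $(q,q+1)$, and in indices $(q+1,q+2)$ give respectively
$$\lambda_k\lambda_{k+1}=1,\qquad\kappa\lambda_q=1,\qquad\kappa|A|=\lambda_q.$$
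As $\lambda_q>0$, we obtain $\kappa=|A|^{-1/2}$ and $\lambda_k=|A|^{(-1)^{q-k}/2}$. The factor in front of the sum in (6.1) is therefore
$$|A|^{(-1)^q\chi(W)/2}\prod_{k\ge q+2}|C_k(W;A)|^{(-1)^{k-q-1}}.$$

Each homology class is represented by $|\partial C_{q+2}|$ cycles, and
$$|\partial C_{q+2}|\prod_{k\ge q+2}|C_k|^{(-1)^{k-q-1}}=\prod_{k\ge q+2}|H_k|^{(-1)^{k-q-1}}.$$
Thus $z(\partial W)=\mathcal G(W)$. For closed $W$ this says $\mathcal G(W)=1$.

So $(X,A,Q)$ is a Chern–Simons datum, $z$ is a Chern–Simons invariant for it, and (1.2) holds. By Lemma 4.3 the partition function determines $Z$ up to unitary isomorphism. ∎

## 7. Constructing the theories

In this section we start from a Chern–Simons datum and prove Theorem A(a). The main tool is a gluing formula for Gauss sums.

**Lemma 7.1.** *Let $C$ be an $n$-dimensional $X$-manifold. Let $U_i$ be $(n+1)$-dimensional $X$-manifolds, each containing $C$ in its boundary. Then there are vectors $\psi_i$, in a finite-dimensional Hilbert space depending only on $C$, with*
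$$\mathcal G(\overline U_i\cup_CU_j)=\langle\psi_i,\psi_j\rangle.$$

*Proof.* Let $\mathcal E(U,U')$ be the space of sections of $Y$ over $U$ which vanish on $U'$. Its $k$th homotopy group is $H^{q+1-k}(U,U';A)$. By Poincaré duality, (1.1) reads
$$\mathcal G(U)=|A|^{(-1)^q\chi(U)/2}\int_{\mathcal E(U,\partial U)}Q\,d\mu.$$
For $U=\overline U_i\cup_CU_j$, the space of integration is the homotopy fibre product of $\mathcal E(U_i,\partial U_i\setminus C)$ and $\mathcal E(U_j,\partial U_j\setminus C)$ over $\mathcal E(C,\partial C)$.

Fix a point $\rho$ in each component of $\mathcal E(C,\partial C)$. Given a section $b_i$ over $U_i$ extending $\rho$, double $U_i$ along $\partial U_i\setminus C$ and use the zero section on the second copy. This gives a $Y$-manifold $\hat b_i$ whose boundary depends only on $\rho$.

If this boundary has any filling, fix one, called $E$, and put $\varphi(b_i)=Q(\overline E\cup\hat b_i)$. Bordism invariance gives
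$$Q(U,b_i\cup b_j)=\overline{\varphi(b_i)}\,\varphi(b_j).$$
Let $\psi_i(\rho)$ be $|A|^{(-1)^q\chi(U_i)/2}$ times the integral of $\varphi$ over the homotopy fibre above $\rho$. Then
$$\mathcal G(U)=|A|^{-(-1)^q\chi(C)/2}\sum_\rho\mu(\rho)\,\overline{\psi_i(\rho)}\,\psi_j(\rho).\qquad∎$$

### Existence and uniqueness of $z$

Suppose $\partial U_1=\partial U_2=M$. Apply Lemma 7.1 with $C=M$ to $U_1$, $U_2$ and $U_3=M\times I$. Since $\mathcal G=1$ on closed manifolds, $\langle\psi_i,\psi_j\rangle=1$ for $i,j\in\{1,2\}$. So $\psi_1=\psi_2$, and pairing with $\psi_3$ gives $\mathcal G(U_1)=\mathcal G(U_2)$.

Thus $g(\partial U)=\mathcal G(U)$ is a well-defined multiplicative function on null-bordant manifolds. Lemma 7.1 also shows that $\mathcal G(M\times I)\ge0$ for every closed $M$. If $M$ bounds, then $|g(M)|^2=\mathcal G(M\times I)$.

The closed $X$-manifolds with $\mathcal G(M\times I)\neq0$ form a free commutative monoid under disjoint union. The phase of $g$ is a homomorphism on its null-bordant elements. Since $U(1)$ is divisible, this extends to a homomorphism $\theta$ on the whole monoid.

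Put $z(M)=\theta(M)\,\mathcal G(M\times I)^{1/2}$ on the monoid, and $z(M)=0$ otherwise. Then $z$ extends $g$. It satisfies $z(\overline M)=\overline{z(M)}$ because $z(\overline M)z(M)=\mathcal G(M\times I)\ge0$.

For any Chern–Simons invariant $z$ and any bordant $M$ and $M'$, the product $\overline{z(M)}z(M')$ is determined by the datum. So the bordism classes on which $z$ is not identically zero form a subgroup $\Omega^+\subset\Omega_n(X)$ which is independent of $z$. Two invariants differ by a character of $\Omega^+$, and this character extends to $\Omega_n(X)$.

### Positivity

Let $W_i$ be $X$-manifolds with boundary $\Sigma$. Call $W_i$ and $W_j$ equivalent if $\overline W_i\cup W_j$ represents an element of $\Omega^+$. There are finitely many equivalence classes, and $z(\overline W_i\cup W_j)=0$ for inequivalent manifolds.

Fix a member $C$ of one class. For each $W_i$ in that class, choose a closed $M_i$ with $z(M_i)\ne0$ such that there is a bordism $U_i$, relative to $\Sigma$, from $C$ to $W_i\sqcup M_i$. Then
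$$\overline{z(M_i)}\,z(M_j)\,z(\overline W_i\cup W_j)=\mathcal G(\overline U_i\cup_CU_j).$$
By Lemma 7.1, $z$ is positive.

Now let $W_i$ be oriented manifolds with boundary $\Sigma$, and define $Z$ by (1.2). The space $\mathcal F(\overline W_i\cup W_j)$ is a homotopy fibre product over $\mathcal F(\Sigma)$. Hence
$$Z(\overline W_i\cup W_j)=\sum_{\sigma\in\pi_0\mathcal F(\Sigma)}\mu(\Sigma,\sigma)\,\langle v_i(\sigma),v_j(\sigma)\rangle .$$
Here $v_i(\sigma)$ is the $\mu$-weighted formal sum of the extensions of $\sigma$ to $W_i$, and the pairing is that defined by $z$. So $Z$ is positive. By Lemma 4.3 it is the partition function of a unique unitary TQFT.

Finally, every field on $S^1\times S^{n-1}$ extends over $S^1\times D^n$, whose Gauss sum is $1$. The space of these fields is equivalent to the free loop space of $\Phi$, which has total measure $1$. Therefore
$$\dim Z(S^{n-1})=Z(S^1\times S^{n-1})=1,$$
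and the theory is simple. This proves Theorem A(a). ∎

## 8. Countability and finite images

In this section we deduce Corollary B from the classification.

(i) By Postnikov theory there are countably many fibrations $X$ up to equivalence, and each carries countably many local systems $A$. For fixed $X$ and $A$ there are finitely many choices of $Q$ and $z$. So there are countably many simple theories, and countably many finite direct sums of them.

(ii) We may assume that $Z$ is simple and $\Sigma$ is connected. Let $Q$ take values in the $r$th roots of unity.

We first show that *the phases of the nonzero Gauss sums lie in a finite set*. The function $c\mapsto Q(W,c)$ is quadratic. Indeed, its third difference is evaluated on a bordism class coming from the fibrewise smash product of three copies of $K(A,q+1)$. This smash product is $(3q+2)$-connected, so the class vanishes in dimension $2q+2$.

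The sum $\sum_cQ(W,c)$ is therefore a product of sums $S_p$ over the $p$-primary parts of $H_{q+1}(W;A)$. Each $S_p$ is an integer in a cyclotomic field of $p$-power conductor, and $|S_p|^2$ is zero or a power of $p$. That field has a unique prime above $p$. So if $S_p\neq0$, then $S_p/\overline{S_p}$ is a unit all of whose conjugates have modulus one. It is thus a root of unity in $\mathbb Q(e^{2\pi i/r})$, which proves the claim.

If $e$ is the exponent of $\Omega_n(X)$, then $z(M)^e$ is a Gauss sum for every $M$. So the phases of the nonzero values of $z$ also lie in a finite set.

The trace of a diffeomorphism of $\Sigma$ on $Z(\Sigma)$ is $Z(M)$, where $M$ is its mapping torus. The number of cells needed to build $M$ is bounded in terms of $\Sigma$. Hence the number of fields on $M$ up to homotopy, their measures, and the orders of the groups $H_k(M;A)$ range over finite sets. So do the numbers $|z(M,x)|^2=\mathcal G(M\times I)$. By (1.2), the character of the representation takes finitely many values.

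The closure of the image is a compact group of unitary matrices with finitely many traces. Every element of its identity component has the same trace as the identity, and so is the identity. Hence the group is finite. ∎
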